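\documentclass[11pt]{amsart}
\usepackage{amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\Ac}{\mathcal{A}}
\newcommand{\Gc}{\mathcal{G}}
\newcommand{\Hc}{\mathcal{H}}
\newcommand{\Sc}{\mathcal{S}}
\newcommand{\eps}{\varepsilon}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\lnew}{\lambda_{\mathrm{new}}}
\newcommand{\one}{\mathbf{1}}

\title[Lyapunov exponents of random covers]{The second Lyapunov exponent of random covers of translation surfaces}
\author{Claude}
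\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the largest new Lyapunov exponent of a random cover of a generic translation surface tends to $\frac12$ with the degree. This is the value conjectured by Kontsevich and Zorich for the second exponent in large genus. When the base is a torus with a single branch point, we obtain the upper bound only.
\end{abstract}

\maketitle

\section{Introduction}

How far do long straight lines on a typical translation surface of large genus deviate from equidistribution? Here a translation surface is a closed Riemann surface $X$ with a nonzero holomorphic $1$-form and a nonempty finite set $\Sigma$ of marked points containing the zeros of the form. The deviation is measured by the second Lyapunov exponent of the Kontsevich--Zorich cocycle.

We begin with the background; see \cite{Yo,Zo06} for full accounts. Translation surfaces of unit area and genus $g$, with prescribed orders of vanishing on $\Sigma$, form a \emph{stratum}. Fix a connected component $\Hc$ of a stratum. The Teichm\"uller flow on $\Hc$ is ergodic for the Masur--Veech measure. Parallel transport of $H^1(X,\RR)$ along this flow is the \emph{Kontsevich--Zorich cocycle}, and its Lyapunov exponents are $\pm\lambda_i$, where
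\[
1=\lambda_1>\lambda_2\geq\dots\geq\lambda_g\geq0 .
\]
On almost every surface in $\Hc$, the homology class of a vertical segment of length $L$ departs from its asymptotic direction by as much as $L^{\lambda_2+o(1)}$ \cite{Zo97,Fo}. The exponents are defined in the same way for other loci carrying an ergodic $\mathrm{SL}(2,\RR)$-invariant probability measure.

On the basis of numerical experiments, Kontsevich and Zorich conjectured that as $g\to\infty$ one has $\lambda_2\to1$ for hyperelliptic components and $\lambda_2\to\frac12$ for all other components \cite{KZ,Zo06}; see also \cite{Yu}. The hyperelliptic case is a theorem of Eskin, Kontsevich, M\"oller and Zorich \cite{EKMZ}. The value $\frac12$ expresses square-root cancellation. We are not aware of a proof that it is the limit of $\lambda_2$ along any sequence of loci of growing genus.

We settle this question for random covers, the model of large genus surfaces used in \cite{HiM,CMN} for the Laplacian. For $X\in\Hc$, the group $F=\pi_1(X\setminus\Sigma)$ is free of rank
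\[
d=2g+|\Sigma|-1 .
\]
Thus $d\geq3$ unless $X$ is a torus with one marked point. A homomorphism $\rho:F\to S_n$ defines a degree $n$ cover $X_\rho\to X$ unbranched outside $\Sigma$, and $X_\rho$ is again a translation surface. As $X$ moves in $\Hc$, this cover sweeps out an invariant locus that is finite over $\Hc$. The cohomology of $X_\rho$ is the sum of the pullback of $H^1(X)$ and the kernel of the trace map. Both summands are invariant, and we write $\lnew(\rho)$ for the top exponent on the second one (or $0$ if it vanishes). If $X_\rho$ is connected, the second exponent of the locus is
\[
\lambda_2(\rho)=\max\{\lambda_2(\Hc),\lnew(\rho)\},
\]
where $\lambda_2(\Hc)=0$ for $g=1$.

Let $\rho_n$ be uniformly distributed in $\Hom(F,S_n)$. With probability tending to one, $X_{\rho_n}$ is connected and has genus $(d-1)n/2+o(n)$; the genus is given by the Riemann--Hurwitz formula and \cite{Ni}. Our main result is as follows.

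\begin{thm}\label{thm:main}
Let $\Hc$ be a component of a stratum with $d\geq3$. For every $\eta>0$,
\[
\lim_{n\to\infty}\PP\left(\left|\lnew(\rho_n)-\tfrac12\right|\leq\eta\right)=1 .
\]
If $d=2$, then $\PP\left(\lnew(\rho_n)\leq\frac12+\eta\right)\to1$.
\end{thm}

In genus two, $\lambda_2(\Hc)$ equals $\frac13$ or $\frac12$ \cite{Ba}. Covers of the torus with one marked point are the square-tiled surfaces. Hence we obtain the following.

\begin{cor}
If the base has genus two, or is a torus with at least two marked points, then $\lambda_2(\rho_n)\to\frac12$ in probability. A random square-tiled surface with $n$ squares has $\lambda_2\leq\frac12+\eta$ with probability tending to one.
\end{cor}

Theorem \ref{thm:main} does not prove the conjecture for the strata themselves, since our loci have measure zero in the strata containing them. Nor do we prove the lower bound for square-tiled surfaces.

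Permutations enter the proof only through norm estimates. What we really show is the next statement, whose terms are defined in Sections \ref{sec:cohomology} and \ref{sec:tempered}. Roughly, $\Lambda(\nu)$ is the mean top exponent of the cocycle twisted by a representation with law $\nu$. A representation is $M$-tempered if, on words of length at most $M$, its norms are nearly dominated by those of the regular representation.

\begin{thm}\label{thm:rep}
For every $\eta>0$ there are $M,b>0$, depending only on $\Hc$ and $\eta$, with the following property. Let $V\neq0$ be a finite dimensional Hilbert space, and let $\nu$ be an invariant probability measure on $\Hom(F,U(V))$ that gives mass at least $1-b$ to the $M$-tempered representations. Then $\Lambda(\nu)\leq\frac12+\eta$. If $d\geq3$, then also $\Lambda(\nu)\geq\frac12-\eta$.
\end{thm}

\begin{rem}
By the strong convergence theorem of Collins and Male \cite{CM}, Theorem \ref{thm:rep} also applies to Haar measure on $\Hom(F,U(n))$ for large $n$.
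\end{rem}

\subsection{The analogy with random graphs}

On a $(q+1)$-regular graph, non-backtracking walks of length $\ell$ number about $q^\ell$. On a Ramanujan graph, their distribution deviates from uniformity by about $q^{\ell/2}$. The exponents $1$ and $\frac12$ above correspond to these two rates. The upper bound in Theorem \ref{thm:main} is thus an analog of Friedman's theorem \cite{Fr}, and the lower bound is an analog of the Alon--Boppana inequality.

For graphs, the lower bound is easy: one test function gives an eigenvalue. Here a class that grows quickly for a while may later be contracted, because the monodromy changes along the flow and time tends to infinity before $n$ does. We get around this by showing that \emph{every} new class grows at the right rate for most futures.

\subsection{Earlier work}

Forni \cite{Fo} proved that $\lambda_2<1$, and Avila and Viana \cite{AV} proved that the spectrum of a stratum is simple. The sum of the exponents is given by the formula of \cite{EKZ}, and its large genus behavior follows from \cite{Ag,CMSZ}. The sum does not locate the top of the spectrum. Twists by characters of $F$ are studied in \cite{BS,Fo2}, in connection with spectral measures and weak mixing.

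Our method comes from the work of Calder\'on, Magee and Naud \cite{CMN} on resonances of Schottky surfaces. They write a fixed power of a twisted transfer operator as a polynomial in the random permutations. The theorem of Bordenave and Collins \cite{BC} replaces the permutations by the regular representation, and Buchholz's version \cite{Bu} of Haagerup's inequality \cite{Ha} then bounds the norm by the $\ell^2$ norm of the coefficients. This halves the trivial exponent. Strong convergence was first applied to hyperbolic surfaces by Hide and Magee \cite{HiM}. For later work on Pollicott--Ruelle resonances and twisted transfer operators, see \cite{Mo,Na}.

\subsection{Outline of the proof and of the paper}

Renormalizing the vertical flow replaces the generators of $F$ by long words, of some length $R$. The induced map on twisted cohomology is a matrix whose entries are sums of at most $R$ distinct prefixes of these words. Following \cite{CMN}, we would like to bound its norm by $R^{1/2+o(1)}$. Haagerup's inequality loses a factor equal to the word length, so it is useless here. However, these words have length $R^{o(1)}$ in the mapping class group of the surface with one more puncture, and that group has the rapid decay property \cite{BM}. Renormalization preserves the uniform measure on $\Hom(F,S_n)$, so a bound at one fixed scale $R$ bounds the exponent.

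For the lower bound, suppose a class grows more slowly than $R^{1/2}$ for a positive proportion of futures. We build two approximate primitives of it, by averaging along forward and along backward orbits. By the same $\ell^2$ bound they are weakly close to each other. Each is also weakly close to a step function, and the two step functions jump at different points. So both primitives are nearly constant, and the class is nearly zero. This is a quantitative form of the classical arguments of Hopf and Liv\v{s}ic. The passage from expansion on average to a Lyapunov exponent is standard in the theory of random matrix products.

Section \ref{sec:prelim} recalls renormalization and twisted cohomology, and Section \ref{sec:apriori} contains estimates on interval exchanges. In Section \ref{sec:strong} we deduce Theorem \ref{thm:rep} from Proposition \ref{prop:key}, which is proved in Section \ref{sec:growth}. Section \ref{sec:final} completes the proof of Theorem \ref{thm:main}.

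\section{Preliminaries}\label{sec:prelim}

\subsection{Interval exchanges and renormalization}\label{sec:iet}

Let $\Ac$ be an alphabet of $d$ letters, and identify $F$ with the free group on $\Ac$. Write $|w|$ for the word length, and put $\|\varphi\|=\max_{\alpha\in\Ac}|\varphi(\alpha)|$ for $\varphi\in\mathrm{Aut}(F)$.

An irreducible permutation $\pi$ and a positive probability vector $\xi=(\xi_\alpha)_{\alpha\in\Ac}$ define an interval exchange $T=T_\xi$ of $I=[0,1)$, which translates intervals $I_\alpha$ of lengths $\xi_\alpha$. Let $U^+$ be the set of endpoints in $(0,1)$ of the $I_\alpha$, and $U^-$ the same set for the intervals $T(I_\alpha)$. We discard the null set of $\xi$ for which $T^lv=u$ for some $l\geq0$, $v\in U^-$ and $u\in U^+$.

Let $\alpha(x)$ be the letter such that $x\in I_{\alpha(x)}$. The \emph{itineraries} $W_j(x)=W_j(\xi,x)\in F$, $j\in\ZZ$, are defined by $W_0(x)=e$ and $W_{j+1}(x)=W_j(x)\alpha(T^jx)$. They satisfy $|W_j(x)|=|j|$ and
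\begin{equation}\label{eq:W}
W_{i+j}(x)=W_i(x)W_j(T^ix).
\end{equation}

Let $\mathsf t$ and $\mathsf b$ be the letters such that $I_{\mathsf t}$ and $T(I_{\mathsf b})$ are rightmost. A \emph{Rauzy move} removes the shorter of these two intervals and passes to the first return map, which again exchanges $d$ intervals. There are two types of move.
\begin{itemize}
\item \emph{Top}, when $T(I_{\mathsf b})\subset I_{\mathsf t}$. Every $\mathsf b$ in an itinerary is followed by $\mathsf t$, while a visit to the new interval labelled $\mathsf t$ is not preceded by $\mathsf b$. The new itinerary is obtained by contracting each factor $\mathsf{bt}$ to $\mathsf b$.
\item \emph{Bottom}, when $I_{\mathsf t}\subset T(I_{\mathsf b})$. Every $\mathsf t$ is preceded by $\mathsf b$, while a visit to the new interval labelled $\mathsf b$ is not followed by $\mathsf t$. The new itinerary is obtained by contracting each factor $\mathsf{bt}$ to $\mathsf t$.
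\end{itemize}
We attach to these moves the automorphisms $\mathsf b\mapsto\mathsf{bt}$ and $\mathsf t\mapsto\mathsf{bt}$ respectively, the other letters being fixed. Moves are the arrows of a finite graph on permutations, the Rauzy diagram. Composing along a path $p$ gives $\varphi_p\in\mathrm{Aut}(F)$, which sends each letter to the itinerary of the corresponding return.

We use the following standard form of Veech's coding of the Teichm\"uller flow; see \cite{Ve} and \cite[\S\S3--4]{AGY}.

\begin{prop}\label{prop:coding}
There are a permutation $\pi$, an open simplex $\Delta$ whose closure consists of positive probability vectors, and a countable partition mod $0$ of $\Delta$ into simplices $\Delta_p$, indexed by loops $p$ at $\pi$, with these properties.
\begin{enumerate}
\item For $\xi\in\Delta_p$, the Rauzy moves of $T_\xi$ begin with $p$. They lead to the first return map on an interval $[0,e^{-r(\xi)})$, which is a rescaled copy of $T_{\Gc\xi}$. The map $\Gc:\Delta_p\to\Delta$ is bijective, and each word $\varphi_p(\alpha)$ contains every letter.
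\item The map $\Gc$ preserves an ergodic probability measure $\mu$ with density bounded above and below. There is $D$ such that, conditionally on the first $k$ loops, the law of $\Gc^k\xi$ is at most $D\mu$, for every $k$.
\item The mean $\tau=\int r\,d\mu$ is finite and positive. The suspension with roof $r$ of the natural extension of $\Gc$ is a finite extension of the Teichm\"uller flow on $\Hc$.
\end{enumerate}
\end{prop}

If $p_1,p_2,\dots$ are the successive loops of $\xi$, we put
\[
\varphi_k=\varphi_k^\xi=\varphi_{p_1}\circ\dots\circ\varphi_{p_k},\qquad r_k=\sum_{l<k}r\circ\Gc^l .
\]
The words $\varphi_k(\alpha)$ are the \emph{words of level $k$}. They are the itineraries of the returns to $[0,e^{-r_k})$ of $d$ subintervals. The iterates of these subintervals before their return partition $I$, and we call them the \emph{floors of level $k$}. Their widths are comparable to $e^{-r_k}$, by the compactness of $\overline\Delta$. Since the widths add up to $1$,
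\begin{equation}\label{eq:heights}
C^{-1}e^{r_k}\leq\|\varphi_k\|\leq Ce^{r_k}.
\end{equation}

\subsection{Mapping classes}\label{sec:mcg}

Suspending an interval exchange gives a translation surface $X$ in which $I$ is a horizontal segment. The loops that follow the vertical flow from $I_\alpha$ back to $I$, and close up along $I$, form a free basis of $\pi_1(X\setminus\Sigma)$. This is our identification with $F$. Two suspensions with the same permutation are homeomorphic by a map respecting these bases, and a Rauzy move is a change of basis on one surface.

It follows that every loop at $\pi$, even one that traverses some arrows backwards, acts on $F$ as an element of the mapping class group $G$ of $X\setminus\Sigma$ with a fixed base point. We regard $G$ as a subgroup of $\mathrm{Aut}(F)$. By the Birman exact sequence, it contains $F$ as the group of inner automorphisms \cite{FM}. Let $|\cdot|_G$ be a word length on $G$. Since the Rauzy diagram is finite, a loop with $N$ arrows is a product of $N$ loops from a fixed finite set. Hence
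\begin{equation}\label{eq:looplength}
|\varphi_p|_G\leq CN .
\end{equation}

\subsection{Twisted cohomology and its relation to Lyapunov exponents}\label{sec:cohomology}

Let $\sigma$ be a unitary representation of $F$ on a finite dimensional space $V\neq0$. A \emph{cocycle} is a map $c:F\to V$ with $c(ww')=c(w)+\sigma(w)c(w')$. Its values on the letters can be prescribed freely. The \emph{coboundaries} are the cocycles $\partial v(w)=\sigma(w)v-v$. We put
\[
\|c\|=\Big(\sum_{\alpha\in\Ac}\|c(\alpha)\|^2\Big)^{1/2},\qquad [c]=\min_{v\in V}\|c+\partial v\| .
\]
Then $[\,\cdot\,]$ is a norm on the nonzero space $H^1(F,\sigma)$. If $\varphi\in\mathrm{Aut}(F)$, then $c\circ\varphi$ is a cocycle for $\sigma\circ\varphi$. Define
\[
A_k(\xi,\sigma):H^1(F,\sigma)\to H^1(F,\sigma\circ\varphi_k^\xi),\qquad c\mapsto c\circ\varphi_k^\xi .
\]

\begin{lem}\label{lem:crude}
There is $C_0\geq1$, independent of $\sigma$, $\xi$ and $k$, such that every nonzero class $c$ satisfies
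\[
\big|\log[c\circ\varphi_k]-\log[c]\big|\leq C_0(1+r_k).
\]
\end{lem}

\begin{proof}
Since $\|c(w)\|\leq|w|\|c\|$, we have $[c\circ\varphi]\leq\sqrt d\,\|\varphi\|[c]$. Inner automorphisms preserve $[\,\cdot\,]$, because $w\mapsto c(\gamma w\gamma^{-1})$ differs from $\sigma(\gamma)c$ by a coboundary. The Lipschitz metric is symmetric up to a constant factor on the thick part of Outer space \cite{HM,AB}. Applied to roses, this says that $\varphi^{-1}$ agrees up to an inner automorphism with some $\psi$ such that $\|\psi\|\leq C\|\varphi\|^C$, where $C=C(d)$. Hence $[c]\leq C\sqrt d\,\|\varphi\|^C[c\circ\varphi]$. Now use \eqref{eq:heights}.
\end{proof}

Call a probability measure $\nu$ on $\Hom(F,U(V))$ \emph{invariant} if it is preserved by $\sigma\mapsto\sigma\circ\varphi_p$ for each loop $p$ of Proposition \ref{prop:coding}. The map $(\xi,\sigma)\mapsto(\Gc\xi,\sigma\circ\varphi_1^\xi)$ then preserves $\mu\times\nu$. By subadditivity we may define
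\begin{equation}\label{eq:Lambda}
\Lambda(\nu)=\lim_{k\to\infty}\frac1{k\tau}\iint\log\|A_k\|\,d\mu\,d\nu=\inf_{k\geq1}\frac1{k\tau}\iint\log\|A_k\|\,d\mu\,d\nu .
\end{equation}

For $\rho:F\to S_n$, let $\rho^0$ be the representation of $F$ on the vectors of $\CC^n$ with sum zero.

\begin{prop}\label{prop:relation}
For each loop $p$ we have $\lnew(\rho\circ\varphi_p)=\lnew(\rho)$. Let $\Sc\subset\Hom(F,S_n)$ be nonempty and stable under all the maps $\rho\mapsto\rho\circ\varphi_p$, and let $\nu$ be the law of $\rho^0$ for $\rho$ uniform in $\Sc$. Then $\nu$ is invariant, and $\Lambda(\nu)$ is the mean of $\lnew$ over $\Sc$.
\end{prop}

\begin{proof}
For $\xi\in\Delta_p$, flowing for time $r(\xi)$ carries the cover with monodromy $\rho$ to the one with monodromy $\rho\circ\varphi_p$. So both lie in the same locus, which gives the first claim. The maps $\rho\mapsto\rho\circ\varphi_p$ permute the finite set $\Sc$, so $\nu$ is invariant.

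By Shapiro's lemma, the complex cohomology of the punctured cover is $H^1(F,\CC)\oplus H^1(F,\rho^0)$. Parallel transport on the second summand is $A_k$. This summand contains the new part of $H^1(X_\rho,\CC)$. The quotient is detected by loops around the punctures, which are merely permuted, so its exponents vanish. Since $\lnew\geq0$, the top exponent on $H^1(F,\rho^0)$ is $\lnew$. As $r_k/k\to\tau$, Kingman's theorem gives the last claim.
\end{proof}

\section{Deterministic estimates for itineraries}\label{sec:apriori}

This section collects four lemmas on interval exchanges. No representation appears in them.

For almost every $\xi$ we have $r_k/k\to\tau$. By the convergence case of Marchese's Khinchin theorem \cite{Ma}, almost every $\xi$ also satisfies, for every $\eps>0$ and some $c_\eps>0$,
\begin{equation}\label{eq:dioph}
|T^lv-u|\geq c_\eps(l+1)^{-1-\eps}\qquad(l\geq0,\ v\in U^-,\ u\in U^+).
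\end{equation}
Fix $\delta>0$. By Egorov's theorem, we can choose a measurable set $\Omega\subset\Delta$ with $\mu(\Omega)\geq1-\delta$ on which $r_k/k\to\tau$ uniformly and the constants $c_\eps$ are uniform. A word is \emph{admissible} if it equals $W_j(\xi,x)$ for some $\xi\in\Omega$, $x\in I$ and $j\in\ZZ$. By \eqref{eq:W}, factors and inverses of admissible words are admissible.

From now on, $\eps>0$ is arbitrarily small and may change from line to line. Implied constants may depend on $\Hc$, $\Omega$ and $\eps$. They never depend on $\xi\in\Omega$ or on a representation.

\begin{lem}\label{lem:towers}
Uniformly for $\xi\in\Omega$, the words of level $k$ have length $e^{k\tau+o(k)}$, and the floors of level $k$ have width $e^{-k\tau+o(k)}$. Both $\sum_{l\leq k}\|\varphi_{p_l}\|$ and the number $N_k$ of Rauzy moves in $p_1\cdots p_k$ are at most $e^{o(k)}$.
\end{lem}

\begin{proof}
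Each word of level $k$ contains every word of level $k-1$. So its length lies between $\|\varphi_{k-1}\|$ and $\|\varphi_k\|$, and \eqref{eq:heights} applies. The widths are comparable to $e^{-r_k}$.

Uniform convergence of $r_k/k$ gives $\max_{l<k}r\circ\Gc^l=o(k)$. Applying \eqref{eq:heights} to $\Gc^{l-1}\xi$, we get $\|\varphi_{p_l}\|\leq e^{o(k)}$ for $l\leq k$. Each move increases the total length of the return words, so a loop $p$ has at most $d\|\varphi_p\|$ arrows.
\end{proof}

\begin{lem}\label{lem:short}
An admissible word $w$ with $|w|\leq j$, where $j\geq1$, satisfies $|w|_G\ll j^\eps$.
\end{lem}

\begin{proof}
We may assume that $w$ is a positive itinerary of some $\xi\in\Omega$. Choose $k\ll\log(2j)$ such that all words of level $k$ are longer than $j$. Then $w$ is a factor of a product of two of them. Hence it is a product of at most three prefixes of words of level $k$, or their inverses.

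A prefix of a word of level $l$ is a product of at most $\|\varphi_{p_l}\|$ words of level $l-1$ and one prefix of such a word. By induction and Lemma \ref{lem:towers}, $w$ is a product of at most $e^{o(k)}$ elements $\varphi_l(\alpha)^{\pm1}$ with $l\leq k$. In $G$, the inner automorphism by $\varphi_l(\alpha)$ is the conjugate by $\varphi_l$ of the inner automorphism by $\alpha$. By \eqref{eq:looplength}, its length is $\ll N_k+1\leq e^{o(k)}$.
\end{proof}

The next lemma says that a long itinerary nearly determines both the starting point and the interval exchange.

\begin{lem}\label{lem:cylinder}
For every $j\neq0$ and $w\in F$,
\[
(\mu\times\mathrm{Leb})\{(\xi,x)\in\Omega\times I:W_j(\xi,x)=w\}\ll|j|^{-d-1+\eps}.
\]
\end{lem}

\begin{proof}
Since $T$ preserves Lebesgue measure, \eqref{eq:W} reduces us to $j>0$, and we may assume that $j$ is large. Let $k$ be the largest integer with $e^{k\tau}\leq j^{1-\eps}$. For $\xi\in\Omega$, Lemma \ref{lem:towers} shows that every orbit segment of length $j/4$ runs through a whole word of level $k+1$. It therefore visits every floor of level $k$.

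First fix $\xi\in\Omega$. The set of $x$ with itinerary $w$ is an interval, on which $T,\dots,T^j$ are translations. One of these maps sends the midpoint into the floor containing $0$. So the interval has length at most $e^{-k\tau+o(k)}$.

Next suppose that $W_j(\xi,x)=W_j(\xi',x')$ with $\xi\in\Omega$. We claim that $\xi$ and $\xi'$ have the same first $N_k$ moves, where $N_k$ is that of $\xi$. Assume that the first $s<N_k$ moves agree. At each of them, the new itineraries come from the old ones by the same contraction rule. So a common stretch of the old itineraries gives a common stretch of the new ones, after we discard at most one letter at each end. Each discarded letter accounts for at most $\|\varphi_k\|$ iterates of $T$.

After $s$ moves, the common stretch thus covers at least $j-2N_k\|\varphi_k\|\geq j/2$ of the original times. Away from its ends, the orbit of $x$ along this stretch visits every floor of level $k$. In particular, it visits each of the $d$ intervals obtained from $\xi$ after $s+1$ moves. If move $s+1$ of $\xi$ is of top type, the stretch therefore contains a $\mathsf t$ preceded by a letter other than $\mathsf b$. This excludes bottom type for $\xi'$. If the move is of bottom type, the stretch contains a $\mathsf b$ followed by a letter other than $\mathsf t$, which excludes top type for $\xi'$. The claim follows.

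The vectors $\xi'$ with these $N_k$ moves form the projective image of the standard simplex under the incidence matrix of $\varphi_k$. This matrix has determinant $1$ and column sums $|\varphi_k(\alpha)|$. So the image has relative volume $\prod_\alpha|\varphi_k(\alpha)|^{-1}=e^{-dk\tau+o(k)}$. Fubini's theorem completes the proof.
\end{proof}

\begin{lem}\label{lem:split}
Let $\xi\in\Omega$ and $m\geq1$, and let $h:I\to\RR$ be bounded with integral zero. Then $h=f^++f^-$ almost everywhere, where $f^\pm$ has integral zero on each level set of $x\mapsto W_{\pm m}(x)$, and
\[
\|f^\pm\|_\infty\ll m^{1+\eps}\|h\|_\infty .
\]
The functions $f^\pm$ depend measurably on $\xi$ and $h$.
\end{lem}

\begin{proof}
Let $P_m^\pm=\bigcup_{0\leq i<m}T^{\mp i}U^\pm$. The word $W_{\pm m}$ is constant between consecutive points of $P_m^\pm\cup\{0,1\}$. The two sets $P_m^\pm$ are disjoint by \eqref{eq:dioph}, and we now bound the distance $\kappa$ between them.

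Given $y\in P_m^-$, let $z$ be a nearest point of $P_m^+$. Write $T^iz=u\in U^+$ with $i\geq0$ minimal. The closed interval between $y$ and $z$ does not meet $P_i^+$, so $T^i$ is a translation on it. Hence $|y-z|=|T^lv-u|$ for some $v\in U^-$ and $l<2m$. By \eqref{eq:dioph}, $\kappa\gg m^{-1-\eps}$.

Put $H(x)=\int_0^xh$ and $\chi(x)=\min\{1,\mathrm{dist}(x,P_m^+)/\kappa\}$. The Lipschitz function $H\chi$ vanishes on $P_m^+\cup\{0,1\}$, and $H(1-\chi)$ vanishes on $P_m^-\cup\{0,1\}$. Take $f^+$ and $f^-$ to be their derivatives.
\end{proof}

\section{Tempered representations and the proof of Theorem \ref{thm:rep}}\label{sec:strong}

\subsection{Temperedness at a finite scale}\label{sec:tempered}

Let $\sigma_F$ be the left regular representation of $F$. Representations are extended linearly to the group algebra $\CC[F]$.

\begin{defn}
A unitary representation $\sigma$ of $F$ is \emph{$M$-tempered} if
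\[
\|\sigma(f)\|\leq\tfrac{11}{10}\|\sigma_F(f)\|
\]
for every $f\in\CC[F]$ supported on words of length at most $M$.
\end{defn}

The following estimate at a single scale is the core of the paper. Its proof occupies Section \ref{sec:growth}.

\begin{prop}\label{prop:key}
Fix $\eta\in(0,\frac12)$, $\delta>0$, and $\Omega$ as in Section \ref{sec:apriori}. Let $k$ be sufficiently large in terms of these data, and put $R=e^{k\tau}$. Every $R^2$-tempered finite dimensional unitary representation $\sigma$ has the following properties.
\begin{enumerate}
\item For all $\xi\in\Omega$, we have $\|A_k(\xi,\sigma)\|\leq R^{1/2+\eta}$.
\item If $d\geq3$, then every nonzero $c\in H^1(F,\sigma)$ satisfies
\[
\mu\big\{\xi\in\Omega:[c\circ\varphi_k^\xi]\leq R^{1/2-\eta}[c]\big\}<\delta .
\]
\end{enumerate}
\end{prop}

\subsection{The proof of Theorem \ref{thm:rep}}

Let $\eta,\delta,k,R$ be as in Proposition \ref{prop:key}, and take $M=R^2$ and $b=\delta$. Probabilities and expectations refer to $\mu\times\nu$. Put $Y=C_0(1+r_k)$. Since $r_k/k\to\tau$ in $L^1(\mu)$ and $\mu$ is invariant, every event $E$ and every $l\geq0$ satisfy
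\begin{equation}\label{eq:UI}
\EE\big[(Y\circ\Gc^l)\one_E\big]\leq C_0k\tau\,\PP(E)+o(k),
\end{equation}
where the error term is independent of $E$, $l$ and $\nu$.

Outside an event of probability at most $2\delta$, we have $\xi\in\Omega$ and $\sigma$ is $M$-tempered. Use Proposition \ref{prop:key}(1) outside this event and Lemma \ref{lem:crude} on it. Then \eqref{eq:Lambda} and \eqref{eq:UI} give
\begin{equation}\label{eq:up}
\Lambda(\nu)\leq\tfrac12+\eta+2C_0\delta+o(1)\qquad(k\to\infty).
\end{equation}

Now let $d\geq3$. Choose a class $c_\sigma\in H^1(F,\sigma)$ of norm one, measurably in $\sigma$. For $i\geq0$ put
\[
\sigma_i=\sigma\circ\varphi_{ik}^\xi,\qquad c_i=c_\sigma\circ\varphi_{ik}^\xi,\qquad Z_i=\log[c_{i+1}]-\log[c_i].
\]
Let $E_i$ be the event that $Z_i\leq(\frac12-\eta)k\tau$.

By invariance, $\sigma_i$ has law $\nu$, so it fails to be $M$-tempered with probability at most $\delta$. Condition on $\sigma$ and on the first $ik$ loops of $\xi$. This determines $\sigma_i$ and $c_i$, while $\xi'=\Gc^{ik}\xi$ has law at most $D\mu$. Since $c_{i+1}=c_i\circ\varphi_k^{\xi'}$, Proposition \ref{prop:key}(2) gives
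\[
\PP(E_i)\leq\delta+2D\delta .
\]
On $E_i$ we still have $Z_i\geq-Y\circ\Gc^{ik}$, by Lemma \ref{lem:crude}. Hence \eqref{eq:UI} shows that, uniformly in $i$,
\[
\EE Z_i\geq\left(\tfrac12-\eta\right)k\tau-(1+C_0)(1+2D)\delta k\tau-o(k).
\]
We have $\log\|A_{Jk}\|\geq Z_0+\dots+Z_{J-1}$. Letting $J\to\infty$ in \eqref{eq:Lambda}, we obtain
\begin{equation}\label{eq:low}
\Lambda(\nu)\geq\tfrac12-\eta-(1+C_0)(1+2D)\delta-o(1).
\end{equation}

The constants $C_0$ and $D$ do not depend on $\delta$. Taking $\delta$ small and then $k$ large in \eqref{eq:up} and \eqref{eq:low} proves the theorem, with $2\eta$ in place of $\eta$.\qed

\section{Growth of twisted cohomology classes}\label{sec:growth}

In this section we prove Proposition \ref{prop:key}. Throughout, $R=e^{k\tau}$ is large, $\sigma$ is $R^2$-tempered, and $c$ is a cocycle with $\|c\|=[c]=1$. Every class of norm one has such a representative.

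\subsection{The rapid decay inequality}

The following theorem plays the role that Buchholz's inequality has in \cite{CMN}. It is the main result of \cite{BM}, applied to the surface obtained by removing $\Sigma$ and the base point from $X$. The group $G$ has finite index in the mapping class group of that surface.

\begin{thm}[Behrstock--Minsky]\label{thm:BM}
There are $C,s>0$ such that every $f\in\CC[G]$ supported on $\{|\cdot|_G\leq\ell\}$ acts by convolution on $\ell^2(G)$ with norm at most $C(1+\ell)^s\|f\|_2$.
\end{thm}

\begin{cor}\label{cor:RD}
Let $1\leq j\leq R^2$. If $f\in\CC[F]$ is supported on admissible words of length at most $j$, then
\begin{equation}\label{eq:RD}
\|\sigma(f)\|\ll j^\eps\|f\|_2 .
\end{equation}
If $w$ is such a word, then
\begin{equation}\label{eq:sqrt}
\|c(w)\|\ll j^{1/2+\eps}.
\end{equation}
\end{cor}

\begin{proof}
As a representation of $F$, the space $\ell^2(G)$ is a multiple of $\sigma_F$. So \eqref{eq:RD} follows from temperedness, Lemma \ref{lem:short} and Theorem \ref{thm:BM}.

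For \eqref{eq:sqrt} we may take $w$ positive, since $\|c(w^{-1})\|=\|c(w)\|$. The cocycle identity gives $c(w)=\sum_\alpha\sigma(f_\alpha)c(\alpha)$, where $f_\alpha$ is the sum of those prefixes of $w$ that are followed by $\alpha$. The prefixes are distinct, so $\|f_\alpha\|_2\leq j^{1/2}$.
\end{proof}

Words of level $k$ have length $R^{1+o(1)}$. Thus \eqref{eq:sqrt} gives $\|c\circ\varphi_k^\xi\|\ll R^{1/2+\eps}$ for $\xi\in\Omega$, which proves Proposition \ref{prop:key}(1).

\subsection{Approximate primitives}

Put
\[
\Theta=\big\{\xi\in\Omega:[c\circ\varphi_k^\xi]\leq R^{1/2-\eta}\big\},\qquad L=\lceil R^{1+\eta}\rceil .
\]
For $\xi\in\Theta$, the bound at scale $R$ persists up to the larger scale $L$.

\begin{lem}\label{lem:slow}
For $\xi\in\Theta$, $x\in I$ and $0\leq t\leq2L$, we have $\|c(W_t(x))\|\ll R^{1/2+\eps}$.
\end{lem}

\begin{proof}
Write $w_\alpha=\varphi_k(\alpha)$. Choose $v$ such that $c'=c+\partial v$ satisfies $\|c'(w_\alpha)\|\leq R^{1/2-\eta}$ for all $\alpha$. By \eqref{eq:sqrt}, $\|\partial v(w_\alpha)\|\ll R^{1/2+\eps}$.

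The $w_\alpha$ form a free basis of $F$. So $\sum_\alpha(w_\alpha+w_\alpha^{-1})$ has norm $2\sqrt{2d-1}$ in $\sigma_F$ \cite{Ke}, and temperedness gives
\[
\sum_\alpha\|\partial v(w_\alpha)\|^2\geq\left(2d-\tfrac{11}{5}\sqrt{2d-1}\right)\|v\|^2\geq\tfrac1{10}\|v\|^2 .
\]
Hence $\|v\|\ll R^{1/2+\eps}$.

Now write $W_t(x)=uzu'$. Here $u$ and $u'$ are factors of words of level $k$, and $z$ is a product of $\ll LR^{-1+\eps}$ words of level $k$. The cocycle identity gives
\[
\|c(z)\|\leq\|c'(z)\|+2\|v\|\ll LR^{-1+\eps}R^{1/2-\eta}+R^{1/2+\eps}\ll R^{1/2+\eps}.
\]
By \eqref{eq:sqrt}, $c(u)$ and $c(u')$ obey the same bound.
\end{proof}

Define $V$-valued functions on $\Theta\times I$ by
\[
g^\pm(\xi,x)=\frac1L\sum_{t=0}^{L-1}c(W_{\pm t}(x)).
\]
By \eqref{eq:W} and Lemma \ref{lem:slow},
\begin{equation}\label{eq:primitive}
c(\alpha(x))+\sigma(\alpha(x))g^+(\xi,Tx)-g^+(\xi,x)=\frac{c(W_L(x))}{L}=O(R^{-1/2}).
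\end{equation}
We want to show that $g^+$ is nearly constant in a weak sense. For a bounded measurable $f:\Theta\times I\to\RR$ and a $V$-valued function $g$, write
\[
\langle f,g\rangle=\int_\Theta\int_If(\xi,x)g(\xi,x)\,dx\,d\mu(\xi)\in V .
\]

\begin{lem}\label{lem:close}
We have $\|\langle f,g^+-g^-\rangle\|\ll R^{-\eta/2+\eps}\|f\|_\infty$.
\end{lem}

\begin{proof}
Fix $\xi\in\Theta$. With $y=T^{-t'}x$, \eqref{eq:W} gives
\[
c(W_t(x))-c(W_{-t'}(x))=\sigma(W_{t'}(y))^{-1}c(W_{t+t'}(y)).
\]
Average over $0\leq t,t'<L$, change variables from $x$ to $y$, and group the terms according to $l=t+t'$. We get
\[
\int_If\,(g^+-g^-)\,dx=\frac1{L^2}\sum_{l=0}^{2L-2}\int_I\sigma(a_{l,y})\,c(W_l(y))\,dy,
\]
where
\[
a_{l,y}=\sum_{\substack{0\leq t'<L\\0\leq l-t'<L}}f(\xi,T^{t'}y)\,W_{t'}(y)^{-1}\in\CC[F].
\]
The words in this sum are admissible and have distinct lengths. So $\|\sigma(a_{l,y})\|\ll L^{1/2+\eps}\|f\|_\infty$ by \eqref{eq:RD}. By Lemma \ref{lem:slow}, the whole expression is $\ll L^{-1/2+\eps}R^{1/2+\eps}\|f\|_\infty$. Integrate in $\xi$.
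\end{proof}

\begin{lem}\label{lem:step}
Fix a sign and let $1\leq m<L$. Suppose that for each $\xi\in\Theta$, the function $f(\xi,\cdot)$ has integral zero on every level set of $W_{\pm m}$. Then
\[
\|\langle f,g^\pm\rangle\|\ll m^{-d/2+\eps}\|f\|_\infty .
\]
\end{lem}

\begin{proof}
The cocycle identity gives
\begin{align*}
g^+&=\sum_{j=0}^{L-1}\frac{L-1-j}{L}\,\sigma(W_j(x))\,c(\alpha(T^jx)),\\
g^-&=-\sum_{j=1}^{L-1}\frac{L-j}{L}\,\sigma(W_{-j}(x))\,c(\alpha(T^{-j}x)).
\end{align*}
Each term with $j<m$ is a function of $W_{\pm m}(x)$, so it contributes nothing to $\langle f,g^\pm\rangle$. Collecting the remaining terms, we find
\[
\langle f,g^\pm\rangle=\sum_\alpha\sigma(a_\alpha)c(\alpha).
\]
Here $a_\alpha\in\CC[F]$ is supported on admissible words $w$ with $m\leq|w|<L$, and
\[
|a_\alpha(w)|\leq\|f\|_\infty\,\omega(w),\qquad\omega(w)=(\mu\times\mathrm{Leb})\{(\xi,x)\in\Omega\times I:W_{\pm|w|}(\xi,x)=w\}.
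\]
For each $j$ we have $\sum_{|w|=j}\omega(w)\leq1$. So Lemma \ref{lem:cylinder} gives $\sum_{|w|=j}\omega(w)^2\ll j^{-d-1+\eps}$. The part of $a_\alpha$ supported on $J\leq|w|<2J$ therefore has $\ell^2$ norm $\ll J^{-d/2+\eps}\|f\|_\infty$. Apply \eqref{eq:RD} to each such part, and sum over $J=m,2m,4m,\dots$.
\end{proof}

\subsection{The proof of the lower bound}

\begin{proof}[Proof of Proposition \ref{prop:key}(2)]
Suppose that $\mu(\Theta)\geq\delta$, and put $m=\lceil R^{\eta/4}\rceil$. Let $h$ be a bounded measurable function on $\Theta\times I$ with $\int_Ih(\xi,x)\,dx=0$ for every $\xi$. Split $h=f^++f^-$ by Lemma \ref{lem:split}. Then
\[
\langle h,g^+\rangle=\langle f^+,g^+\rangle+\langle f^-,g^-\rangle+\langle f^-,g^+-g^-\rangle .
\]
Lemmas \ref{lem:close} and \ref{lem:step} yield
\begin{equation}\label{eq:constant}
\|\langle h,g^+\rangle\|\ll m^{1+\eps}\left(m^{-d/2+\eps}+R^{-\eta/2+\eps}\right)\|h\|_\infty\ll R^{-\eta/10}\|h\|_\infty ,
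\end{equation}
once $\eps$ is small enough in terms of $\eta$. The last inequality is the only place where we need $d\geq3$.

Let $v_0=\langle1,g^+\rangle/\mu(\Theta)$, and fix a letter $\alpha$. Apply \eqref{eq:constant} to
\[
h=\xi_\alpha^{-1}\one_{I_\alpha}-1\qquad\text{and}\qquad h=\xi_\alpha^{-1}\one_{T(I_\alpha)}-1 .
\]
These functions are bounded uniformly on $\Delta$. So the mean of $g^+$ over $x\in I_\alpha$, averaged over $\xi\in\Theta$, equals $v_0+O(\delta^{-1}R^{-\eta/10})$. The same holds with $T(I_\alpha)$ in place of $I_\alpha$. Averaging \eqref{eq:primitive} over $x\in I_\alpha$ and then over $\xi\in\Theta$, we obtain
\[
c(\alpha)+\sigma(\alpha)v_0-v_0=O(\delta^{-1}R^{-\eta/10}).
\]
This holds for every letter, so $1=[c]\leq\|c+\partial v_0\|\ll\delta^{-1}R^{-\eta/10}$. The implied constant does not depend on $\sigma$, $c$ or $k$. For large $k$ this is a contradiction.
\end{proof}

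\section{Proof of the main theorem}\label{sec:final}

\subsection{Input from random permutations}

The only probabilistic result we need is \cite[Theorem 3]{BC}, in the form used in \cite{CMN}.

\begin{thm}[Bordenave--Collins]\label{thm:BC}
For every $f\in\CC[F]$, the norm $\|\rho_n^0(f)\|$ converges in probability to $\|\sigma_F(f)\|$.
\end{thm}

\begin{cor}\label{cor:tempered}
For every $M$, the probability that $\rho_n^0$ is $M$-tempered tends to one.
\end{cor}

\begin{proof}
The elements of $\CC[F]$ supported on words of length at most $M$ form a finite dimensional space, on which $f\mapsto\|\sigma_F(f)\|$ is a norm. Its unit sphere has a finite $\frac1{20}$-net for the $\ell^1$ norm. By Theorem \ref{thm:BC}, with probability tending to one, $\|\rho_n^0(f)\|\leq\frac{21}{20}$ at every point of this net. Since $\|\rho_n^0(f-f')\|\leq\|f-f'\|_1$, the bound $\frac{11}{10}$ then holds on the whole sphere.
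\end{proof}

\subsection{Proof of Theorem \ref{thm:main}}

Fix $\eta>0$, and let $M$ and $b$ be given by Theorem \ref{thm:rep}. Let $q_n$ be the probability that $\rho_n^0$ is not $M$-tempered. By Corollary \ref{cor:tempered}, $q_n\to0$. Consider
\[
\Sc_n=\left\{\rho\in\Hom(F,S_n):\lnew(\rho)>\tfrac12+\eta\right\}.
\]
By Proposition \ref{prop:relation}, this set is stable under the maps $\rho\mapsto\rho\circ\varphi_p$.

Suppose that $\PP(\rho_n\in\Sc_n)>q_n/b$, and let $\nu$ be the law of $\rho^0$ for $\rho$ uniform in $\Sc_n$. Then $\nu$ is invariant and gives mass at least $1-b$ to the $M$-tempered representations. So $\Lambda(\nu)\leq\frac12+\eta$ by Theorem \ref{thm:rep}. But $\Lambda(\nu)$ is the mean of $\lnew$ over $\Sc_n$, which exceeds $\frac12+\eta$. This contradiction shows that $\PP(\rho_n\in\Sc_n)\leq q_n/b\to0$.

When $d\geq3$, the same argument applies to the set of $\rho$ with $\lnew(\rho)<\frac12-\eta$, using the lower bound in Theorem \ref{thm:rep}.\qed

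\end{document}
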